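\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{$C^{2,1/3-}$ solutions to the Einstein--Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $\frac13$ is the Onsager exponent of relativistic perfect fluids, with or without self-gravitation. For every $\theta<\frac13$ and every non-conformal analytic barotropic pressure law, we construct classical solutions of the Einstein--Euler equations, with metric of class $C^{2,\theta}$, which have strictly increasing total entropy and are not determined by their past. We also obtain an $h$-principle. The proof is a convex integration scheme for the metric. A finite Picard iteration absorbs the errors of a first, slow oscillation into the decomposition of the defect, after which a single fast oscillation suffices.
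\end{abstract}

\maketitle

\section{Introduction}
Let $d\ge2$, $\T^d=(\R/2\pi\Z)^d$ and $\cM=[0,t_*]\times\T^d$, with coordinates $x^0=t,x^1,\dots,x^d$. We study the Einstein--Euler equations
\begin{equation}\label{e:EE}
G(g)=(\rho+p(\rho))\,U\otimes U+p(\rho)\,g^{-1}\quad\text{in }\cM .
\end{equation}
Here $g$ is a Lorentzian metric for which the slices $\{t=\mathrm{const}\}$ are spacelike, $G(g)$ is its Einstein tensor with upper indices, $\rho$ is the energy density, and the velocity $U$ satisfies $g(U,U)=-1$, $U^0>0$. Throughout, $p$ is real analytic on an open interval $I$ containing the values of $\rho$, and
\begin{equation}\label{e:eos}
H:=\rho+p>0,\qquad p'>0,\qquad p'\ne\tfrac1d\qquad\text{on }I .
\end{equation}
This includes all the linear laws $p=c^2\rho$, $c>0$, except the conformal one. A \emph{solution} consists of $g\in C^2$ and continuous $\rho,U$ satisfying \eqref{e:EE} pointwise. By the Bianchi identity, the relativistic Euler equations
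\begin{equation}\label{e:RE}
\dv_g\big(H\,U\otimes U+p\,g^{-1}\big)=0
\end{equation}
then hold in the sense of distributions. The entropy density $s(\rho)>0$ is defined, up to a factor, by $s'=s/H$. If $\rho$ and $U$ are $C^1$, then \eqref{e:RE} implies $\dv_g(sU)=0$, so the total entropy
\[S(t)=\int_{\T^d}s(\rho)\,U^0\sqrt{-\det g}\;dx\]
is constant. Our main theorem identifies the H\"older exponent at which this conservation law fails.

\begin{theorem}\label{t:main}
Let $\bar g=-dt^2+\bar R(t)^2dx^2$, $\bar\rho(t)$, $\bar U=\partial_t$ be a smooth Friedmann solution of \eqref{e:EE}. For any $0<\theta<\frac13$ and $\varepsilon>0$ there are two solutions $g^{(1)},g^{(2)}\in C^{2,\theta}(\cM)$, with densities and velocities in $C^\theta(\cM)$, such that $\|g^{(i)}-\bar g\|_{C^{2,\theta}}<\varepsilon$ and:
\begin{itemize}
\item[(a)] for both, $S\in C^1([0,t_*])$ and $S'>0$;
\item[(b)] they coincide for $t\le t_*/2$, but the sets of points at Lorentzian distance less than $3t_*/4$ from $\{t=0\}$ have different volumes. In particular they do not differ by a change of coordinates.
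\end{itemize}
If $\theta>\frac13$, then every solution of \eqref{e:RE} with $g\in C^1$ and $\rho,U\in C^\theta$ satisfies $\dv_g(sU)=0$.
\end{theorem}

The construction also applies in special relativity.

\begin{theorem}\label{t:SR}
Let $g$ be the Minkowski metric on $\cM$, $\bar\rho\in I$ and $0<\theta<\frac13$. Arbitrarily close in $C^\theta(\cM)$ to the state $(\bar\rho,\partial_t)$ there are two distinct distributional solutions of \eqref{e:RE} which coincide for $t\le t_*/2$ and satisfy $S\in C^1$, $S'>0$.
\end{theorem}

These are the relativistic counterparts of Onsager's conjecture \cite{On}. For incompressible fluids, conservation of energy above $\frac13$ was proved in \cite{CET}. Its failure below $\frac13$ was proved by Isett \cite{Is}, following \cite{DS09,DS13}; see \cite{BDSV} for dissipative solutions and \cite{GR} for two dimensions. For Newtonian compressible fluids, Giri and Kwon \cite{GK} constructed entropy solutions with exponent below $\frac17$, and Mao and Qu \cite{MQ} recently proved an Onsager-type theorem on $\T^3$. Ideal magnetohydrodynamics is treated in \cite{GS}.

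Onsager's theory was extended to relativistic fluids by Eyink and Drivas \cite{ED}, who showed that in Minkowski space anomalous entropy production requires regularity at most $\frac13$. The last assertion of Theorem \ref{t:main} follows from the same commutator argument (see also \cite{GMS}) and is included for completeness. The new part is the converse. Entropy is of course produced by shocks, and weak solutions of \eqref{e:EE} allowing for shocks have been constructed under symmetry assumptions, for instance in \cite{LR}. To our knowledge, no continuous solution of \eqref{e:EE} or \eqref{e:RE} with non-constant entropy was known, for any H\"older exponent. Part (b) shows moreover that geometric uniqueness, which holds for smooth data \cite{FB}, fails among metrics of class $C^{2,\theta}$.

\begin{remark}
We prove that the \emph{total} entropy increases. We do not claim the local inequality $\dv_g(sU)\ge0$. The conformal law $p=\rho/d$ is not covered: it forces the scalar curvature to vanish, and our perturbations do not preserve this constraint.
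\end{remark}

\subsection{Connection to the Monge--Amp\`ere equation and reduction to convex integration}
Very weak solutions of the Monge--Amp\`ere equation are constructed by prescribing the linearized curvature $\operatorname{curl}\operatorname{curl}$ of $\nabla v\otimes\nabla v$, and by measuring the failure of the equation through a positive definite defect; see \cite{CHI1}. We treat \eqref{e:EE} in a similar way. As in Synge's $g$-method \cite{Sy}, the metric is the only unknown, and the matter is read off from its curvature. The constraints and the conservation laws are then automatic.

Let $\cX$ be the set of pointwise states $X=(g,\rho,U)$, that is, $g$ is a Lorentzian matrix with $g^{00}<0$, $\rho\in I$, $g(U,U)=-1$ and $U^0>0$. Put $\Pi=g^{-1}+U\otimes U$. A symmetric contravariant tensor $A$ is \emph{spatial} if its contraction with $U$ vanishes. For such $A$ let
\begin{equation}\label{e:F}
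\widehat A=A+(\tr A)\,U\otimes U,\qquad \cF(X,A)=\rho\,U\otimes U+p(\rho)\Pi+\widehat A .
\end{equation}
If $G(g)=\cF(X,A)$, we call $A$ the \emph{defect} of $g$. It plays the role of a Reynolds stress, and \eqref{e:EE} says that $A=0$. A small positive definite defect is an open condition on $g$ in $C^2$, and such metrics can be approximated by solutions.

\begin{theorem}\label{t:h}
Let $0<\theta<\frac13$, $\Gamma\ge1$, and let $\cK\subset\cX$ be compact. There is $\delta_*>0$ with the following property. Suppose that $\underline g\in C^2(\cM)$ satisfies $G(\underline g)=\cF(X,A)$, where $X=(\underline g,\rho,U)$ takes values in $\cK$ and $\Gamma^{-1}\delta\,\Pi\le A\le\Gamma\delta\,\Pi$ for a constant $0<\delta\le\delta_*$. Then $\underline g$ is a $C^1$ limit of $C^{2,\theta}$ solutions of \eqref{e:EE}.
\end{theorem}

\subsection{Strategy of proof}
A shear wave removes a rank-one piece of the defect. Waves in different directions interact, and adding them at successively higher frequencies lowers the exponent. Cao, Hirsch and Inauen \cite{CHI1} overcame this difficulty for the Monge--Amp\`ere equation, building on K\"all\'en \cite{Ka}. Their first oscillation is only slightly faster than the data. Its errors are too large to be neglected, so they are absorbed into the decomposition of the defect by a finite Picard iteration. The iteration gains because the algebraic form of the errors allows a fast derivative to be traded for a slow one. What is not absorbed is matched by the second oscillation.

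Our scheme has a similar outline. As in \cite{CHI1}, the first oscillation is slow; ours is a travelling wave, which rearranges the defect into rank-one pieces with disjoint supports. Its errors are absorbed in Lemma \ref{l:decomposition}, with profiles integrated repeatedly as in \cite{CHI2}. The slow derivative is the one along $U$. The velocity component of a wave is much larger than its other components, but it contributes to the linearized defect only through this derivative, or multiplied by a first derivative of $(g,U)$; see Lemma \ref{l:wave}. The second oscillation removes all rank-one pieces at once and matches the interaction of the two waves.

Several ingredients come from incompressible fluids. The separation of directions by a linear corrector, the transport of the fast phases by the corrected flow, and our time scale are taken from Giri and Radu \cite{GR}; see also \cite{CL}. Potentials for plane waves go back to \cite{DS09}, estimates on advective derivatives to \cite{IsB}, and space-dependent time cutoffs to \cite{BDSV}. In \cite{GR} the corrector oscillates only in time and solves a linearized evolution equation. Here it also oscillates in space and is much slower than sound. It therefore avoids the sound cone and is given by a local formula, so no partial differential equation has to be solved. We use Gevrey norms in place of mollification.

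\subsection{Organization of the paper}
Section \ref{s:prelim} collects facts on Gevrey norms and on the algebra of \eqref{e:F}. Section \ref{s:stage} proves the stage proposition, assuming the decomposition lemma. The theorems are deduced in Section \ref{s:proofs}, and the decomposition lemma is proved in Section \ref{s:decom}.

\section{Preliminaries}\label{s:prelim}

\subsection{Notations}
We write $\partial$ for any of $\partial_0,\dots,\partial_d$, and $\nabla=(\partial_1,\dots,\partial_d)$. Greek indices run from $0$ to $d$. Traces, lengths of vectors and orthogonality in spacetime refer to $g$. The norm of a tensor field is the maximum of the norms of its coordinate components. A function $F$ is called \emph{Gevrey} if $|\partial^\alpha F|\le C^{|\alpha|+1}(|\alpha|!)^2$ for all $\alpha$. This class contains cutoff functions, and analytic functions on compact sets.

\subsection{Gevrey norms}
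Let $v:\cM\to\R^d$ be smooth, $D=\partial_t+v\cdot\nabla$ and $\lambda,\nu>0$. Put $Z_0=\nu^{-1}D$ and $Z_i=\lambda^{-1}\partial_i$ for $1\le i\le d$, and define
\begin{gather*}
|f|_n=\max_{a_1,\dots,a_n}\sup|Z_{a_1}\cdots Z_{a_n}f|,\\
[f]_{\lambda,\nu}=\sum_{n\ge1}\frac{|f|_n}{(n!)^2},\qquad\|f\|_{\lambda,\nu}=\sup|f|+[f]_{\lambda,\nu}.
\end{gather*}
The suprema are taken over $\cM$, or over the time slab on which $f$ is considered.

\begin{lemma}\label{l:gevrey}
The following statements hold.
\begin{itemize}
\item[(i)] $\|f_1f_2\|_{\lambda,\nu}\le\|f_1\|_{\lambda,\nu}\|f_2\|_{\lambda,\nu}$. If $\lambda'\ge\lambda$ and $\nu'\ge\nu$, then $[f]_{\lambda',\nu'}\le\max\{\lambda/\lambda',\nu/\nu'\}[f]_{\lambda,\nu}$.
\item[(ii)] $[f]_{\lambda,\nu}\le\sum_a\|Z_af\|_{\lambda,\nu}$ and $\|Z_af\|_{2\lambda,2\nu}\le C[f]_{\lambda,\nu}$.
\item[(iii)] If $F$ is Gevrey near the range of $f$ and $[f]_{\lambda,\nu}\le B$, then $\|F(f)\|_{C\lambda,C\nu}\le C$ with $C=C(F,B)$.
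\item[(iv)] If $\|\tilde v-v\|_{\lambda,\nu}\le\nu/\lambda$, then the seminorm $[f]_{C\lambda,C\nu}$ defined with $\tilde v$ is at most the seminorm $[f]_{\lambda,\nu}$ defined with $v$. Here $C=C(d)$.
\end{itemize}
\end{lemma}

\begin{proof}
The Leibniz rule gives $|f_1f_2|_n\le\sum_k\binom nk|f_1|_k|f_2|_{n-k}$, which yields the product estimate. The rest of (i) and the first part of (ii) follow from the definition. Write $\|\cdot\|_r$ for $\|\cdot\|_{r\lambda,r\nu}$. For $1\le r<r'\le2$ we have
\begin{equation}\label{e:cauchy}
\|Z_af\|_{r'}\le\sup_n\,r(n+1)^2(r/r')^n\,[f]_r\le C(r'-r)^{-2}[f]_r ,
\end{equation}
which completes (ii). Fa\`a di Bruno's formula gives, for $n\ge1$,
\[\frac{|F(f)|_n}{(n!)^2}\le\sum_{k\ge1}C^{k+1}\sum_{\substack{n_1+\dots+n_k=n\\ n_i\ge1}}\frac{k!\,n_1!\cdots n_k!}{n!}\prod_{i=1}^k\frac{|f|_{n_i}}{(n_i!)^2}.\]
Since $k!\,n_1!\cdots n_k!\le n!$, we obtain $\|F(f)\|_r\le\sum_{k\ge0}C^{k+1}[f]_r^k$, and (iii) follows from (i). In (iv), the new operator $\tilde Z_0$ equals $Z_0+\sum c^iZ_i$ with $\|c^i\|_1\le1$. Applying \eqref{e:cauchy} $n$ times with $r'-r=1/n$, we see that any $n$ of the new operators map $f$ to a function bounded by $(Cn^2)^n[f]_1\le(Ce^2)^n(n!)^2[f]_1$. This proves (iv).
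\end{proof}

\subsection{Fluid variables}
Let $(g,T)$ be close to $(g,\cF(X,0))$ for some $X\in\cX$. Then $T=\cF((g,\rho,U),A)$ with $\rho,U,A$ depending analytically on $(g,T)$. Indeed, $\tr T=d\,p(\rho)-\rho$ determines $\rho$, because $p'\ne1/d$. The vector $U$ is the unit timelike eigenvector of $T$, whose eigenvalue is simple because $H>0$. Finally, $A=\Pi T\Pi-p(\rho)\Pi$, where $\Pi T\Pi$ is the projection of $T$ to $U^\perp\otimes U^\perp$.

Given $X$, every symmetric tensor can be written uniquely as
\[M=U\otimes y+y\otimes U+B,\]
where $y=y(M)\in U^\perp$ and $B$ is the sum of a spatial tensor and a multiple of $U\otimes U$. Define
\[r(M)=\frac{\tr M}{d\,p'-1},\qquad\cA(M)=\Pi M\Pi-p'\,r(M)\,\Pi .\]
Note that $\cA(U\otimes y+y\otimes U)=0$ for $y\in U^\perp$. If $A$ is spatial, then $\cA(\widehat A)=A$ and $y(\widehat A)=0$.

\begin{lemma}\label{l:taylor}
Let $T=\cF(X,A)$, and let $A$, $h$ and $M=U\otimes y+y\otimes U+B$ be small. The variables associated with $(g+h,T+M)$ are
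\begin{gather*}
\tilde\rho=\rho+r(M)+\dots,\qquad\tilde U=U+\frac yH+\frac{|y|^2}{2H^2}U+\dots,\\
\tilde A=A+\cA(M)-\frac{y\otimes y}H+\dots
\end{gather*}
The dots are finite sums of analytic functions of $(X,h,y,A,B)$, each multiplied by a monomial of type $h$, $yyy$, $yA$, $yB$, $AA$, $AB$ or $BB$.
\end{lemma}

\begin{proof}
By Taylor's theorem at $(g,\cF(X,0))$, it suffices to consider two cases with $h=0$. If $y=0$, then $\tilde U=U$, and the formulas for $\rho$ and $A$ above give the linear terms. If $A=B=0$, put $w=y/H$ and $U^*=(U+w)/\sqrt{1-|w|^2}$. Then
\[T+M=HU^*\otimes U^*+p\,g^{-1}-H\big(w\otimes w+|w|^2U^*\otimes U^*\big).\]
Hence $\tilde\rho=\rho$, $\tilde U=U^*+O(|w|^3)$ and $\tilde A=-Hw\otimes w+O(|w|^3)$.
\end{proof}

We also need a Gevrey version of Nash's decomposition \cite{Na}.

\begin{lemma}\label{l:nash}
For a compact set $\mathcal P$ of positive definite $d\times d$ matrices there are $\xi_1,\dots,\xi_J\in\Z^d\setminus\{0\}$ and Gevrey functions $c_i$ such that $Q=\sum_ic_i(Q)^2\xi_i\otimes\xi_i$ for all $Q$ near $\mathcal P$.
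\end{lemma}

\begin{proof}
Each $Q_0\in\mathcal P$ has positive coordinates in some basis of the symmetric matrices consisting of matrices $\xi\otimes\xi$. After perturbing and rescaling we may take $\xi\in\Z^d$. The square roots of the coordinates are analytic near $Q_0$. Patch these local decompositions together with Gevrey cutoffs whose squares sum to one.
\end{proof}

\subsection{The linearized Einstein tensor}
To a symmetric contravariant tensor $N$ we associate
\begin{equation}\label{e:h}
h_{\mu\nu}=-2\Big(N_{\mu\nu}-\frac{\tr N}{d-1}g_{\mu\nu}\Big),\qquad PN=\frac d{d\tau}\Big|_{\tau=0}G(g+\tau h).
\end{equation}
Since $h_{\mu\nu}-\frac12(\tr h)g_{\mu\nu}=-2N_{\mu\nu}$, the classical formula for the linearization reads
\begin{equation}\label{e:P}
\begin{split}
(PN)^{\mu\nu}={}&g^{\alpha\beta}\partial_\alpha\partial_\beta N^{\mu\nu}-g^{\mu\alpha}\partial_\alpha\partial_\beta N^{\beta\nu}-g^{\nu\alpha}\partial_\alpha\partial_\beta N^{\beta\mu}\\
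&+g^{\mu\nu}\partial_\alpha\partial_\beta N^{\alpha\beta}+(P_1\partial N+P_0N)^{\mu\nu}.
\end{split}
\end{equation}
Here $P_1$ is linear in $\partial g$, and $P_0$ is a sum of terms linear in $\partial^2g$ or quadratic in $\partial g$, with coefficients analytic in $g$. If $g$ is constant, then $PN$ is divergence free.

\section{Stage Proposition}\label{s:stage}

Given $\theta<\frac13$, fix $\beta$ with $\max\{\theta,\frac14\}<\beta<\frac13$. Then fix $b>1$ so close to $1$ that
\begin{equation}\label{e:b}
3\beta b<1,\qquad\frac{2\beta}{b-1}\ge8,\qquad\frac{b-1}\beta+\max\Big\{b,\frac{1-\beta}{2\beta}\Big\}<\frac32 .
\end{equation}
For $0<\delta_0<1$ and $\nu_0\ge1$, let $\lambda_0=\nu_0\delta_0^{-1/2}$ and
\[\delta_{q+1}=\delta_q^{\,b},\qquad K_q=(\delta_q/\delta_{q+1})^{1/(2\beta)},\qquad\lambda_{q+1}=K_q\lambda_q,\qquad\nu_q=\delta_q^{1/2}\lambda_q .\]
The sequence $\nu_q$ is increasing.

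Suppose that $T_q=\cF(X_q,A_q)$ with $X_q=(g_q,\rho_q,U_q)$. We put $v_q^i=U^i_q/U^0_q$ and $D_q=\partial_t+v_q\cdot\nabla$. The norms defined by $(v_q,\lambda_q,\nu_q)$ are denoted by $\|\cdot\|_{(q)}$ and $[\cdot]_{(q)}$. We also put
\[S_q(t)=\int_{\T^d}s(\rho_q)\Big(1+\frac{\tr A_q}{2H(\rho_q)}\Big)U^0_q\sqrt{-\det g_q}\;dx .\]

\begin{proposition}\label{p:stage}
Let $\cK\subset\cX$ be compact and $\Gamma\ge2$. There are $C$ and $\delta_*>0$, depending only on $d,p,s,\beta,b,\cK,\Gamma$, such that the following holds for all $\delta_0\le\delta_*$, $\nu_0\ge1$ and $q\ge0$. Let $T_q=\cF(X_q,A_q)$, where $X_q,A_q$ are smooth, $X_q$ takes values in $\cK$, and
\begin{gather}
\|\nabla X_q\|_{(q)}+\|D_qX_q\|_{(q)}\le\nu_q,\label{e:H1}\\
\Gamma^{-1}\delta_{q+1}\Pi_q\le A_q\le\Gamma\delta_{q+1}\Pi_q,\qquad[A_q]_{(q)}\le\delta_{q+1}.\label{e:H2}
\end{gather}
Then there is a smooth tensor $N$ such that, with $h$ and $P$ defined by \eqref{e:h} for $g=g_q$, each of the two pairs
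\begin{align}
(g_{q+1},T_{q+1})&=\big(g_q+h,\;T_q+G(g_q+h)-G(g_q)\big),\tag{E}\\
(g_{q+1},T_{q+1})&=\big(g_q,\;T_q+PN\big)\tag{M}
\end{align}
satisfies \eqref{e:H1}--\eqref{e:H2} with $q+1$ in place of $q$. Moreover,
\begin{gather}
\|(X_{q+1},T_{q+1})-(X_q,T_q)\|_{C^i}\le C\delta_{q+1}^{1/2}\lambda_{q+1}^i\quad(i=0,1),\label{e:C1}\\
\|h\|_{C^i}\le C\delta_{q+1}^{1/2}\lambda_q^{i-2}\quad(i=0,1,2),\qquad\|h\|_{C^3}\le C\delta_{q+1}^{1/2}\lambda_{q+1},\label{e:C2}\\
\|S_{q+1}-S_q\|_{C^1}\le C\delta_{q+1}^{3/2}K_q\nu_{q+1}.\label{e:C3}
\end{gather}
For every $t_0>0$, the restriction of $N$ to $\{t\le t_0\}$ depends only on the restriction of $(g_q,T_q)$ to this set.
\end{proposition}

\begin{proof}
The proof has eight steps. We drop the index $q$ from $g,T,X,\rho,U,A,\Pi,v,D$ and $K$.

\smallskip
\emph{Step 1: Parameters.} Put $\delta=\delta_{q+1}$, $\lambda=\lambda_q$ and
\begin{gather*}
\Theta=K^{(1-3\beta b)/6},\qquad m=\delta^{-1/2}K^{-1/3},\qquad\nu=\lambda/m,\\
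\mu_j=\Theta^j\lambda\quad(j=0,1,2),\qquad\Lambda=\lceil\lambda_{q+1}/\Theta\rceil .
\end{gather*}
We have $\delta_q=K^{-2\beta/(b-1)}$, $\delta=K^{-2\beta}\delta_q$ and $\delta_{q+2}=K^{-2\beta b}\delta$. Together with \eqref{e:b} and $\nu_q\ge1$, this gives
\begin{equation}\label{e:par}
\begin{gathered}
\delta\le K^{-8},\qquad\lambda^{-2}\le\delta K,\qquad\Theta^4\le K^{1/6},\qquad\nu\ge\Theta\nu_q,\\
m\delta=\delta^{1/2}K^{-1/3},\qquad m^2\delta=K^{-2/3},\qquad\delta K^{-2/3}\Theta^4=\delta_{q+2}.
\end{gathered}
\end{equation}
Both $\Theta$ and $m$ are large when $\delta_*$ is small. Fix an integer $L=L(\beta,b)$ such that $\Theta^{-L}\le\delta^2$.

For $j=0,1,2$ we write $f=O_j(a)$ if $\|f\|_{C\mu_j,C\mu_j/m}\le Ca$. We write $f=O_3(a)$ if $\|f\|_{C\Lambda,C\delta^{1/2}\Lambda}\le Ca$. All these norms are defined with $v$, and $C$ depends only on the quantities listed in the proposition. By \eqref{e:par}, $O_j(a)$ implies $O_{j+1}(a)$. We use Lemma \ref{l:gevrey} a bounded number of times for products, derivatives and compositions, enlarging $C$ each time.

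By \eqref{e:H1} and Lemma \ref{l:gevrey}(ii), $[X]_{(q)}\le C$. Hence analytic functions of $X$, such as $v$, are $O_0(1)$, and their first derivatives are $O_0(\nu)$. Also $A=O_0(\delta)$. Since $\partial_t=D-v\cdot\nabla$, for $j\le2$ we have
\[f=O_j(a)\quad\Longrightarrow\quad\partial f=O_j(\mu_ja),\qquad Df=O_j(\mu_ja/m).\]
Similarly, $f=O_3(a)$ implies $\partial f=O_3(\Lambda a)$ and $Df=O_3(\delta^{1/2}\Lambda a)$.

\smallskip
\emph{Step 2: Plane waves.} For a symmetric tensor $M$ and $j\le2$, we write $M=\cT_j(a)$ if
\[M=U\otimes y+y\otimes U+O_j(a),\qquad y=O_j(ma),\qquad g(U,y)=O_j(a).\]
In this case $y(M)=O_j(ma)$, while $\cA(M)$ and the part $B$ of $M$ in Lemma \ref{l:taylor} are $O_j(a)$.

A \emph{phase of level $j$} is a function $\phi$ on a time slab such that $\phi-\xi\cdot x$ is periodic for some $\xi\in\Z^d$, and
\[\partial\phi=O_j(1),\qquad D\phi=O_j(1/m),\qquad|\nabla\phi|\ge\tfrac12 .\]
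We have $d\phi=\nabla\phi\cdot(dx-v\,dt)+D\phi\,dt$, and the first summand annihilates $U$. Therefore $|d\phi|^2:=g^{-1}(d\phi,d\phi)\ge1/C$.

A \emph{profile} is a $2\pi$-periodic Gevrey function $\gamma$ with mean zero. We denote by $\gamma_l$ its $l$-th periodic primitive with mean zero, so that $\gamma_0=\gamma$. Only finitely many profiles will occur. Every coefficient multiplying $\gamma(n\phi)$ will be supported in the slab of $\phi$, and the product is extended by zero.

\begin{lemma}\label{l:wave}
Let $j\le2$, let $\phi$ be a phase of level $j$, and let $n\ge\mu_j$ be an integer. If $M=\cT_j(a)$ and $M\,d\phi=0$, then
\[P\Big(\frac{\gamma_2(n\phi)}{n^2|d\phi|^2}M\Big)=\gamma(n\phi)M+\gamma_1(n\phi)M_1+\gamma_2(n\phi)M_2,\]
where $M_1,M_2=\cT_j(a\mu_j/n)$ are given by linear differential operators applied to $M$, independent of $\gamma$.
\end{lemma}

\begin{proof}
We first show that $N=\cT_j(a)$ implies $PN=\cT_j(\mu_j^2a)$. Write $N=U\otimes y+y\otimes U+O_j(a)$, and recall that $\nu m=\lambda\le\mu_j$. Since $P_1=O_0(\nu)$ and $P_0=O_0(\lambda\nu)$, the lower order terms in \eqref{e:P} are $O_j(\mu_j^2a)$. Since $\partial U,\partial g=O_0(\nu)$, we have
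\[\partial N=U\otimes\partial y+\partial y\otimes U+O_j(\mu_ja),\qquad g(U,\partial y)=O_j(\mu_ja).\]
Thus $\partial N=\cT_j(\mu_ja)$, which takes care of the first term in \eqref{e:P}. Next, $U^\beta\partial_\beta y=U^0Dy=O_j(\mu_ja)$, and so
\[\partial_\beta N^{\beta\alpha}=fU^\alpha+O_j(\mu_ja),\qquad f=\partial_\beta y^\beta=O_j(\mu_jma).\]
Let $Y^\mu=g^{\mu\alpha}\partial_\alpha f=O_j(\mu_j^2ma)$. The second and third terms in \eqref{e:P} add up to $-U\otimes Y-Y\otimes U+O_j(\mu_j^2a)$, and $g(U,Y)=U^0Df=O_j(\mu_j^2a)$. The fourth term is $g^{-1}U^0Df+O_j(\mu_j^2a)=O_j(\mu_j^2a)$. This proves the claim.

For any function $F$ of one variable we have
\[P(F(\phi)N)=F''(\phi)N_0+F'(\phi)N_1+F(\phi)PN,\]
with $N_0,N_1$ independent of $F$. For $|\tau|\le\mu_j$, the operators $\partial+\tau\partial\phi$ and $D+\tau D\phi$ obey the same bounds as $\partial$ and $D$. The computation above therefore also gives
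\[\tau^2N_0+\tau N_1+PN=e^{-\tau\phi}P(e^{\tau\phi}N)=\cT_j(\mu_j^2a).\]
Taking $\tau=\pm\mu_j$ and subtracting, we find $N_1=\cT_j(\mu_ja)$. If $N\,d\phi=0$, then $N_0=|d\phi|^2N$ by \eqref{e:P}. It remains to take $N=M/(n^2|d\phi|^2)$ and $F(\phi)=\gamma_2(n\phi)$.
\end{proof}

\emph{Step 3: Decomposition.} The next lemma says that any oscillation of the defect along a slowly travelling phase can be realized, up to an error of very high order.

\begin{lemma}\label{l:decomposition}
Let $j\in\{0,1\}$, $n=\lceil\mu_{j+1}\rceil$, and let $\phi$ be a phase of level $j$ with $(D\phi)^{-1}=O_j(m)$. Let $\gamma$ be a profile and let $B=O_j(\delta)$ be spatial. Then there is $N=O_{j+1}(m\delta\lambda^{-2})$ such that
\begin{gather*}
PN=\sum_{l=0}^{2L+2}\gamma_l(n\phi)M_l,\qquad M_l=\cT_j(\delta),\\
\cA(PN)=\gamma(n\phi)B+O_{j+1}(\delta^2).
\end{gather*}
The tensors $N$ and $M_l$ are given by linear differential operators applied to $B$.
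\end{lemma}

The proof is deferred to Section \ref{s:decom}. To apply the lemma we need approximate Lagrangian coordinates. For $k\in\Z$ let $t_k=k/\nu$, and on the slab $|t-t_k|\le2/\nu$ define
\[\Phi_k=x+\sum_{l=1}^L\frac{(t_k-t)^l}{l!}D^{l-1}v,\qquad\text{so that}\qquad D\Phi_k=\frac{(t_k-t)^L}{L!}D^Lv .\]
In the norms $\|\cdot\|_{C\lambda_q,C\nu_q}$, both $D^lv$ and $\nabla D^{l-1}v$ are bounded by $C\nu_q^l$ for $1\le l\le L$. For the latter we use \eqref{e:H1} and $\partial_iDf=D\partial_if+\partial_iv\cdot\nabla f$. Since $\nu\ge\Theta\nu_q$, it follows that
\begin{equation}\label{e:Phi}
\nabla\Phi_k=\mathrm{Id}+O_0(1/\Theta),\qquad D\Phi_k=O_0(\delta^2).
\end{equation}
In particular, $d\Phi_k:U^\perp\to\R^d$ is invertible, with inverse $O_0(1)$.

By \eqref{e:H2}, the matrix
\[Q_k=\delta^{-1}d\Phi_k\,(A-\delta_{q+2}\Pi)\,d\Phi_k^T=O_0(1)\]
stays in a compact set of positive definite matrices which depends only on $\cK$ and $\Gamma$. Apply Lemma \ref{l:nash} to this set. Let $c_{ki}=c_i(Q_k)$, and define $\eta_{ki}\in U^\perp$ by $d\Phi_k(\eta_{ki})=\xi_i$. Let $\chi_k=\chi(\nu t-k)$, where $\chi$ is Gevrey, compactly supported in $(-1,1)$, and $\sum_k\chi_k^2=1$. Then
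\begin{equation}\label{e:dec0}
A-\delta_{q+2}\Pi=\sum_{k,i}B_{ki},\qquad B_{ki}=\delta\chi_k^2c_{ki}^2\,\eta_{ki}\otimes\eta_{ki}=O_0(\delta).
\end{equation}
At each time, the number of non-zero terms in this and in all later sums is bounded by $C$.

\smallskip
\emph{Step 4: First perturbation.} Put $\phi_k=\Phi_k^1+t/m$. By \eqref{e:Phi}, this is a phase of level $0$, hence also of level $1$, and $(D\phi_k)^{-1}=O_0(m)$. Let $n_k=\lceil\mu_1\rceil$ for even $k$ and $n_k=\lceil\mu_2\rceil$ for odd $k$.

Choose $2\pi$-periodic Gevrey functions $f_0,\dots,f_J$ with pairwise disjoint supports, such that each $f_i^2$ has mean one. On the support of $\chi_k$ define
\[f_{ki}=f_i(n_k\phi_k)\,f_0(n_{k+1}\phi_{k+1})=O_2(1),\qquad1\le i\le J .\]
The functions $\chi_kf_{ki}$ have pairwise disjoint supports. For equal $k$, this is seen from the phase $\phi_k$. For the indices $k$ and $k+1$, it is seen from the common phase $\phi_{k+1}$. In all other cases the cutoffs have disjoint supports.

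Write $f_{ki}^2=F_1F_2$, where $F_j$ is the factor with frequency $\lceil\mu_j\rceil$. Then
\[(f_{ki}^2-1)B_{ki}=(F_1-1)B_{ki}+(F_2-1)F_1B_{ki}.\]
Apply Lemma \ref{l:decomposition} to the first summand with $j=0$ and $B=B_{ki}$, and to the second with $j=1$ and $B=F_1B_{ki}$. Let $N^{(1)}=O_2(m\delta\lambda^{-2})$ be the sum of all the resulting tensors. Then $PN^{(1)}=\cT_2(\delta)$, and \eqref{e:dec0} gives
\begin{equation}\label{e:dec1}
A+\cA(PN^{(1)})=\delta_{q+2}\Pi+\sum_{k,i}f_{ki}^2B_{ki}+O_2(\delta^2).
\end{equation}

This perturbation changes the velocity, to leading order, by
\[u=y(PN^{(1)})/H=O_2(m\delta),\]
and we adapt the coordinates to this change. On the slab $|t-t_k|\le1/\nu$, the function $-d\Phi_k(u)/U^0$ is a sum of terms $\gamma(n\phi)f$, with $j,n,\phi$ as in Lemma \ref{l:decomposition} and $f=O_j(m\delta)$. We have
\[\gamma(n\phi)f=D\Big(\gamma_1(n\phi)\frac f{nD\phi}\Big)-\gamma_1(n\phi)\,D\Big(\frac f{nD\phi}\Big),\]
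and the last coefficient is $O_j(m\delta/\Theta)$. Using this identity $L$ times, we obtain a function $\Psi_k$, which is a sum of terms $\gamma(n\phi)\,O_j(m^2\delta/n)$, such that
\[U^0D\Psi_k+d\Phi_k(u)=O_2(\delta^2),\qquad\partial\Psi_k=O_2(m^2\delta)=O_2(K^{-2/3}).\]
Thus $\tilde\Phi_k=\Phi_k+\Psi_k$ satisfies
\begin{equation}\label{e:tPhi}
\begin{gathered}
D\tilde\Phi_k=O_2(m\delta),\\
d\tilde\Phi_k(U+u)=d\Psi_k(u)+O_2(\delta^2)=O_2(\delta^{1/2}K^{-1}).
\end{gathered}
\end{equation}
The map $d\tilde\Phi_k:U^\perp\to\R^d$ has an inverse which is $O_2(1)$. Define $\tilde\eta_{ki},u_k\in U^\perp$ by $d\tilde\Phi_k(\tilde\eta_{ki})=\xi_i$ and $d\tilde\Phi_k(U+u_k)=0$. Then
\begin{equation}\label{e:close}
\tilde\eta_{ki}-\eta_{ki}=O_2(K^{-2/3}),\qquad u_k-u=O_2(\delta^{1/2}K^{-1}).
\end{equation}

\emph{Step 5: Second perturbation.} Choose $\xi_i^\perp\in\Z^d\setminus\{0\}$ with $\xi_i^\perp\cdot\xi_i=0$, and put
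\[\varphi_{ki}=\xi_i^\perp\cdot\tilde\Phi_k,\qquad V_k=U+u_k,\qquad z_{ki}=(\delta H)^{1/2}\chi_kf_{ki}c_{ki}\tilde\eta_{ki}=O_2(\delta^{1/2}).\]
Since $m\delta\le1/m$, the function $\varphi_{ki}$ is a phase of level $2$. Since $m\delta\le\delta^{1/2}$, \eqref{e:tPhi} also shows that $\gamma(\Lambda\varphi_{ki})=O_3(1)$ for every profile $\gamma$. By construction, $d\varphi_{ki}$ annihilates $V_k$ and $z_{ki}$. Omitting the indices of $V_k$ and $z_{ki}$, it therefore annihilates
\begin{align*}
M'_{ki}&=V\otimes z+z\otimes V+2g(V,z)\,V\otimes V,\\
M''_{ki}&=H^{-1}\big(z\otimes z+|z|^2\,V\otimes V\big).
\end{align*}
As $g(V,z)=g(u_k,z)$ and $u_k=O_2(m\delta)$, we have
\begin{equation}\label{e:M}
\begin{aligned}
M'_{ki}&=U\otimes z+z\otimes U+(u_k\otimes z+z\otimes u_k)^{\wedge}+O_2(\delta^{3/2}),\\
M''_{ki}&=H^{-1}(z\otimes z)^{\wedge}+O_2(\delta^{3/2}),
\end{aligned}
\end{equation}
where $(\cdot)^\wedge$ is the operation in \eqref{e:F}. In particular, both tensors are $\cT_2(\delta^{1/2}/m)=\cT_2(\delta K^{1/3})$.

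Apply Lemma \ref{l:wave} with $j=2$, $n=\Lambda$ and $\phi=\varphi_{ki}$. We use the profile $\sqrt2\cos(\cdot)$ for $M'_{ki}$ and the profile $\cos(2\,\cdot)$ for $M''_{ki}$. Let $N^{(2)}=O_3(\delta^{1/2}\Lambda^{-2})$ be the sum of the corresponding potentials. Since $\mu_2/\Lambda\le\Theta^3/K$,
\[PN^{(2)}=\sum_{k,i}\Big(\sqrt2\cos(\Lambda\varphi_{ki})M'_{ki}+\cos(2\Lambda\varphi_{ki})M''_{ki}\Big)+\mathcal R,\]
where $\mathcal R$ is a sum of terms $\gamma(\Lambda\varphi_{ki})\,\cT_2(\epsilon)$ with
\[\epsilon:=\delta K^{-2/3}\Theta^3=\delta_{q+2}/\Theta .\]
Put $w=\sum\sqrt2\cos(\Lambda\varphi_{ki})z_{ki}$. From \eqref{e:M} and \eqref{e:close} we obtain
\begin{align}
y(PN^{(2)})&=w+O_3(\delta^{1/2}\Theta^3K^{-1}),\label{e:y2}\\
\cA(PN^{(2)})&=u\otimes w+w\otimes u+\sum_{k,i}\cos(2\Lambda\varphi_{ki})\frac{z_{ki}\otimes z_{ki}}H+O_3(\epsilon).\label{e:A2}
\end{align}
Finally, we set $N=N^{(1)}+N^{(2)}$. It is a differential expression in $(g,T)$ and explicit functions of $(t,x)$, which proves the last assertion of the proposition.

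\smallskip
\emph{Step 6: The new defect.} Since $m\delta\Theta^4\le\delta^{1/2}$, the bounds on $N^{(1)}$ and $N^{(2)}$ give
\begin{equation}\label{e:hb}
\partial^ih=O_3(\delta^{1/2}\lambda^{i-2}),\qquad i=0,1,2,
\end{equation}
and \eqref{e:C2} follows. Put $\varrho=\delta^{3/2}K$, so that $\varrho\le\epsilon$. By \eqref{e:par}, $h=O_3(\varrho)$.

The remainder $G(g+h)-G(g)-PN$ consists of terms of the types
\[h\,\partial^2h,\qquad\partial h\,\partial h,\qquad h\,\partial h\,\partial g,\qquad hh\,\partial^2g,\qquad hh\,\partial g\,\partial g,\]
with coefficients analytic in $(g,h)$. It is therefore $O_3(\delta\lambda^{-2})=O_3(\varrho)$. Thus, in both cases (E) and (M),
\[g_{q+1}=g+O_3(\varrho),\qquad T_{q+1}=T+PN+O_3(\varrho).\]
We have $y:=y(PN)=O_3(\delta^{1/2})$, and the part $B$ of $PN$ is $O_3(\delta K^{1/3})$. Hence Lemma \ref{l:taylor} gives
\begin{equation}\label{e:new}
\begin{aligned}
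\rho_{q+1}&=\rho+r(PN)+O_3(\varrho),\\
U_{q+1}&=U+\frac yH+\frac{|y|^2}{2H^2}U+O_3(\varrho),\\
A_{q+1}&=A+\cA(PN)-\frac{y\otimes y}H+O_3(\varrho).
\end{aligned}
\end{equation}
By \eqref{e:y2}, $y=Hu+w+O_3(\delta^{1/2}\Theta^3K^{-1})$. Moreover, $u\otimes u=O_2(\delta K^{-2/3})$, and the $z_{ki}$ have disjoint supports. Consequently
\[\frac{y\otimes y}H=u\otimes w+w\otimes u+\sum_{k,i}\big(1+\cos(2\Lambda\varphi_{ki})\big)\frac{z_{ki}\otimes z_{ki}}H+O_3(\epsilon).\]
By \eqref{e:close}, $z_{ki}\otimes z_{ki}/H=f_{ki}^2B_{ki}+O_2(\delta K^{-2/3})$. We insert these identities, together with \eqref{e:dec1} and \eqref{e:A2}, into \eqref{e:new}. All the main terms cancel, and $A_{q+1}=\delta_{q+2}\Pi+O_3(\epsilon)$. Since $\Pi_{q+1}-\Pi=O_3(\delta^{1/2})$, we conclude that
\begin{equation}\label{e:Anew}
A_{q+1}=\delta_{q+2}\Pi_{q+1}+O_3(\delta_{q+2}/\Theta).
\end{equation}

\emph{Step 7: The inductive estimates.} By Step 6, the differences $X_{q+1}-X$, $T_{q+1}-T$ and $v_{q+1}-v$ are $O_3(\delta^{1/2})$. This gives \eqref{e:C1}. By Lemma \ref{l:gevrey}(iv), a bound $O_3(a)$ remains valid when $v$ is replaced by $v_{q+1}$ in the definition of the norms. The pair $(\lambda_{q+1},\nu_{q+1})$ is comparable to $\Theta\,(\Lambda,\delta^{1/2}\Lambda)$. So, for $\Theta$ large,
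\[f=O_3(a)\quad\Longrightarrow\quad\|f\|_{(q+1)}\le Ca,\qquad[f]_{(q+1)}\le Ca/\Theta .\]
Now $\nabla X_{q+1}$ and
\[D_{q+1}X_{q+1}=DX+D(X_{q+1}-X)+(v_{q+1}-v)\cdot\nabla X_{q+1}\]
are $O_3(\nu_q+\delta^{1/2}\Lambda)=O_3(\nu_{q+1}/\Theta)$. Hence \eqref{e:H1} holds for $q+1$ when $\delta_*$ is small. Likewise, \eqref{e:Anew} and $\Pi_{q+1}=O_3(1)$ give \eqref{e:H2} for $q+1$.

\smallskip
\emph{Step 8: The entropy.} Insert \eqref{e:new} into the integrand of $S_{q+1}$. The term $|y|^2/(2H^2)$ coming from $U_{q+1}$ cancels the term $-|y|^2/(2H^2)$ coming from $\tr A_{q+1}$. The integrands of $S_{q+1}$ and $S_q$ therefore differ by
\[\sqrt{-\det g}\;\frac sH\Big(r(PN)\,U^0+\tfrac12\tr\cA(PN)\,U^0+y^0\Big)+O_3(\varrho).\]
The first term is linear in $PN$. It is thus a sum of terms $\gamma(n\phi)f$, where $\phi$ is a phase of some level $j\le2$, $f=O_j(1)$ and $n\ge\Theta\mu_j$. For each $t$,
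\[\int_{\T^d}\gamma(n\phi)f\,dx=-\int_{\T^d}\gamma_1(n\phi)\,\nabla\cdot\Big(\frac{f\nabla\phi}{n|\nabla\phi|^2}\Big)dx,\]
and the new coefficient is $O_j(1/\Theta)$. After $L$ such steps the integrand is $O_3(\delta^2)$. Hence $S_{q+1}-S_q=\int F\,dx$ with $F=O_3(\varrho)$. Since
\[\frac d{dt}\int_{\T^d}F\,dx=\int_{\T^d}\big(DF+F\,\nabla\cdot v\big)\,dx,\]
we obtain \eqref{e:C3}.
\end{proof}

\section{Proofs of Theorems \ref{t:main}--\ref{t:h}}\label{s:proofs}

\subsection{The iteration}\label{s:iter}
Suppose that $(g_0,T_0)$ satisfies \eqref{e:H1}--\eqref{e:H2} and that $X_0$ takes values in a compact set $\cK_0$. Let $\cK$ be a compact neighbourhood of $\cK_0$ in $\cX$. If $\delta_0$ is small, independently of $\nu_0$, then \eqref{e:C1} keeps every $X_q$ in $\cK$. We can therefore apply Proposition \ref{p:stage} for all $q$.

If $T_0=G(g_0)$ we use (E), which preserves the identity $T_q=G(g_q)$. If $g_0$ is the Minkowski metric and $\dv T_0=0$ we use (M), which preserves $\dv T_q=0$.

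We have $\lambda_q\le\nu_0\delta_q^{-1/(2\beta)}$ and $\theta<\beta$. By \eqref{e:C1}, \eqref{e:C2} and interpolation, $g_q$ converges in $C^{2,\theta}$, and $(\rho_q,U_q,T_q)$ converges in $C^\theta$. Since $A_q\to0$, the limit $(g,\rho,U)$ solves \eqref{e:EE} in case (E) and \eqref{e:RE} in case (M). Moreover,
\begin{gather}
\|g-g_0\|_{C^{2,\theta}}+\|(\rho,U)-(\rho_0,U_0)\|_{C^\theta}\le C\nu_0^\theta\,\delta_1^{(1-\theta/\beta)/2},\label{e:L1}\\
\|g-g_0\|_{C^0}\le C\delta_1^{1/2}\delta_0,\qquad\|g-g_0\|_{C^1}\le C/\nu_0 .\label{e:L2}
\end{gather}

Put $\kappa=(1-\beta)/(2\beta)$ and $\kappa'=(b-1)/\beta$. Then $\nu_q=\nu_0(\delta_0/\delta_q)^\kappa$ and $K_q^2=\delta_q^{-\kappa'}$. Since $\nu_{q+1}\le K_q\nu_q$, the right hand side of \eqref{e:C3} is at most
\[C\nu_0\,\delta_0^{3/2-\kappa'}(\delta_q/\delta_0)^{3/2-\kappa-\kappa'}.\]
By \eqref{e:b}, the last exponent is positive and $\frac32-\kappa'>b$. Hence $S_q$ converges in $C^1$ to the total entropy $S$ of the limit, and
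\begin{equation}\label{e:L3}
\|S-S_0\|_{C^1}=o(\delta_1)\qquad\text{as }\delta_0\to0\text{ with }\nu_0\text{ fixed.}
\end{equation}

\subsection{Proof of Theorem \ref{t:h}}
Approximate $\underline g$ in $C^2$ by a real analytic metric $g_0$, and put $T_0=G(g_0)$. Then $X_0$ and $A_0$ are analytic, and $X_0$ takes values in a fixed compact neighbourhood of $\cK$. The pointwise bounds in \eqref{e:H2} hold with $\delta_1=\delta$ and with $2\Gamma$ in place of $\Gamma$.

The functions $\nabla X_0$, $D_0X_0$, $A_0$ and $v_0$ have finite norms with respect to $v=0$ and some $(\lambda,\nu)$. By Lemma \ref{l:gevrey}(iv), the same is true with respect to $v_0$. By Lemma \ref{l:gevrey}(i), \eqref{e:H1}--\eqref{e:H2} then hold for all large $\nu_0$. We apply Section \ref{s:iter} and let $\nu_0\to\infty$ in \eqref{e:L2}.\qed

\subsection{Proof of Theorem \ref{t:main}}
Let $\theta<\frac13$ and write $\delta=\delta_1$. We look for initial data of the form
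\[g_0=-dt^2+R(t)^2dx^2,\qquad U_0=\partial_t,\qquad A_0=\delta\alpha(t)\Pi_0,\qquad\alpha(t)=e^{-\sigma t}.\]
With $\omega=\dot R/R$, the identity $G(g_0)=\cF(X_0,A_0)$ becomes
\[\tfrac{d(d-1)}2\,\omega^2=\rho_0+d\delta\alpha,\qquad-(d-1)\dot\omega=H(\rho_0)+(d+1)\delta\alpha .\]
After eliminating $\rho_0$, this is an analytic ordinary differential equation for $(R,\omega)$, which $\bar g$ solves when $\delta=0$. For small $\delta$, the solution with the same initial values exists on $[0,t_*]$ and is analytic in $(\delta,t)$.

Differentiating the first equation and using $s'=s/H$, we get
\[\frac d{dt}(R^ds)=-\frac{d\delta R^ds}H\big(\dot\alpha+(d+1)\omega\alpha\big).\]
Since $S_0=|\T^d|R^ds\,(1+d\delta\alpha/(2H))$, it follows that
\[S_0'=|\T^d|\,\frac{d\delta R^ds\,\alpha}{2H}\Big(\sigma-2(d+1)\omega-\frac{\dot H}H\Big)+O(\delta^2).\]
Fix $\sigma$ larger than the supremum of $|2(d+1)\omega+\dot H/H|$ for the background solution. Then $S_0'\ge c\delta$ for some $c>0$ and all small $\delta$.

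For the second solution, replace $R$ by $R(1+\delta\zeta)$. Here $\zeta\ge0$ is a non-zero Gevrey function supported in $(t_*/2,3t_*/4)$, independent of $\delta$. By symmetry, the velocity of the new metric is $\partial_t$ and its defect is $\delta\tilde\alpha(t)\Pi_0$ for some function $\tilde\alpha$. The fluid variables are analytic functions of the scale factor and its first two derivatives. Therefore $\tilde\alpha$ is Gevrey uniformly in $\delta$. If $\|\zeta\|_{C^3}$ is small enough, then $\alpha/2\le\tilde\alpha\le2\alpha$ and $S_0'\ge c\delta/2$.

Both choices satisfy \eqref{e:H1}--\eqref{e:H2} with the same $\Gamma$ and $\nu_0$, independent of $\delta$. Let $g^{(1)},g^{(2)}$ be the solutions given by Section \ref{s:iter}. For small $\delta$, they are $\varepsilon$-close to $\bar g$ by \eqref{e:L1}, and they satisfy (a) by \eqref{e:L3}. They coincide for $t\le t_*/2$ by the last assertion of Proposition \ref{p:stage}.

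By \eqref{e:L2}, each solution is within $o(\delta)$ of its initial metric in $C^0$. Hence the curves $x=\mathrm{const}$ have speed $1+o(\delta)$, and every causal curve parametrized by $t$ has speed at most $1+o(\delta)$. The Lorentzian distance from $\{t=0\}$ is thus $t+o(\delta)$. The two volumes in (b) differ by
\[|\T^d|\,d\,\delta\int_0^{3t_*/4}R^d\zeta\,dt+o(\delta),\]
which is not zero for small $\delta$.

Now let $\frac13<\theta\le1$. We work on a compact subset of the interior of $\cM$. Let $\rho_\ell,v_\ell$ be the spacetime mollifications of $\rho$ and $v=(U^i/U^0)_i$ at scale $\ell$. Let $U_\ell$, $T_\ell$ and $s_\ell$ be the velocity, the perfect fluid tensor and the entropy density determined by $(g,\rho_\ell,v_\ell)$. Let $T$ be the original perfect fluid tensor and $T^\ell$ its mollification. Taylor's theorem gives
\[T_\ell-T^\ell=O(\ell^{2\theta}+\ell).\]
Contracting $\dv_gT_\ell$ with $U_\ell$ yields the identity
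\[\dv_g(s_\ell U_\ell)=-\frac{s_\ell}{H(\rho_\ell)}\,g(U_\ell,\dv_gT_\ell).\]
The Christoffel symbols are continuous and $\dv_gT=0$. Hence $(\dv_gT_\ell)^\nu=\partial_\mu(T_\ell-T^\ell)^{\mu\nu}+o(1)$ uniformly. Multiply the identity by a test function and integrate by parts. As $\partial\rho_\ell,\partial v_\ell=O(\ell^{\theta-1})$, the right hand side is $O(\ell^{3\theta-1}+\ell^\theta)+o(1)$. Letting $\ell\to0$ gives $\dv_g(sU)=0$.\qed

\subsection{Proof of Theorem \ref{t:SR}}
Write $\delta=\delta_1$. For a positive Gevrey function $\alpha(t)$ with $\dot\alpha<0$ on $[0,t_*]$, put
\[U_0=\partial_t,\qquad\rho_0=\bar\rho-d\delta\alpha,\qquad A_0=\delta\alpha\Pi_0 .\]
Then $T_0$ is diagonal, depends only on $t$, and has $T_0^{00}=\bar\rho$. So $\dv T_0=0$. Conditions \eqref{e:H1}--\eqref{e:H2} hold with $\Gamma$ and $\nu_0$ independent of $\delta$. Section \ref{s:iter}, in case (M), gives a solution which is close to $(\bar\rho,\partial_t)$ by \eqref{e:L1}. By \eqref{e:L3}, its entropy satisfies
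\[S=|\T^d|\,s(\bar\rho)\Big(1-\frac{d\delta\alpha}{2H(\bar\rho)}\Big)+o(\delta)\qquad\text{in }C^1 .\]
Two different functions $\alpha$ which agree on $[0,t_*/2]$ yield the two solutions.\qed

\section{Proof of Lemma \ref{l:decomposition}}\label{s:decom}

We first solve the problem to leading order, and then absorb the errors by iteration.

Let $B=O_j(a)$ be spatial. We claim that there is $M(B)=\cT_j(a)$, depending linearly and pointwise on $B$, such that
\begin{equation}\label{e:alg}
M(B)\,d\phi=0,\qquad\cA(M(B))=B .
\end{equation}
We look for it in the form
\[M(B)=\widehat B+r\,(U\otimes U+p'\Pi)+U\otimes y+y\otimes U,\qquad y\in U^\perp .\]
The trace of this tensor is $r(d\,p'-1)$, so the second identity in \eqref{e:alg} holds for all $r$ and $y$. Put $\omega=d\phi(U)=U^0D\phi$. The components of $M(B)\,d\phi=0$ orthogonal and parallel to $U$ are
\[B\,d\phi+p'r\,\Pi\,d\phi+\omega y=0,\qquad(\tr B+r)\,\omega+d\phi(y)=0 .\]
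They are solved by
\[r=\frac{\omega^2\tr B-B(d\phi,d\phi)}{p'\,\Pi(d\phi,d\phi)-\omega^2},\qquad y=-\frac{B\,d\phi+p'r\,\Pi\,d\phi}\omega .\]
The denominator of $r$ vanishes exactly on the sound cone. It is at least $1/C$, because $p'>0$, $\Pi(d\phi,d\phi)\ge|d\phi|^2\ge1/C$ and $\omega=O_j(1/m)$. Hence $r=O_j(a)$. Since $\omega^{-1}=O_j(m)$, we also have $y=O_j(ma)$. This proves the claim.

Consider now finite formal sums $F=\sum_{l\ge0}\gamma_l(n\phi)B_l$ with spatial coefficients $B_l$. We say that $F$ has size $a$ if $B_l=O_j(a)$ for all $l$. Define
\[\mathcal N(F)=\sum_l\frac{\gamma_{l+2}(n\phi)}{n^2|d\phi|^2}\,M(B_l).\]
By Lemma \ref{l:wave} and \eqref{e:alg},
\[\cA(P\mathcal N(F))=F+E(F),\]
where $E(F)$ is again a sum of the same form. The operator $E$ is linear and differential in the coefficients, and it raises the index $l$ by at most $2$. Since $\mu_j/n\le1/\Theta$, it maps sums of size $a$ to sums of size $a/\Theta$.

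We would like to solve $F+E(F)=\gamma(n\phi)B$. As $E$ loses derivatives, we perform only $L$ steps of the Picard iteration
\[F^{(0)}=\gamma(n\phi)B,\qquad F^{(i)}=F^{(0)}-E(F^{(i-1)}),\qquad i=1,\dots,L .\]
By induction, $F^{(i)}$ has size $\delta$ and involves only indices $l\le2i$, and $F^{(i)}-F^{(i-1)}$ has size $\delta\Theta^{-i}$. Put $N=\mathcal N(F^{(L)})$. Then
\[\cA(PN)=F^{(L)}+E(F^{(L)})=\gamma(n\phi)B+E\big(F^{(L)}-F^{(L-1)}\big),\]
and the last term has size $\delta\Theta^{-L-1}\le\delta^2$.

Finally, $\gamma_l(n\phi)=O_{j+1}(1)$ by Lemma \ref{l:gevrey}(ii) and (iii). This gives the estimate for $\cA(PN)$, as well as $N=O_{j+1}(m\delta\lambda^{-2})$. The form of $PN$ follows from Lemma \ref{l:wave}.\qed

\begin{thebibliography}{99}

\bibitem{BDSV} T. Buckmaster, C. De Lellis, L. Sz\'ekelyhidi Jr. and V. Vicol, \emph{Onsager's conjecture for admissible weak solutions}, Comm. Pure Appl. Math. 72 (2019).

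\bibitem{CHI1} W. Cao, J. Hirsch and D. Inauen, \emph{$C^{1,1/3-}$ very weak solutions to the two dimensional Monge--Amp\`ere equation}, arXiv preprint (2023).

\bibitem{CHI2} W. Cao, J. Hirsch and D. Inauen, \emph{A Nash--Kuiper theorem for isometric immersions beyond Borisov's exponent}, arXiv:2503.13867.

\bibitem{CL} A. Cheskidov and X. Luo, \emph{Sharp nonuniqueness for the Navier--Stokes equations}, Invent. Math. 229 (2022).

\bibitem{CET} P. Constantin, W. E and E. S. Titi, \emph{Onsager's conjecture on the energy conservation for solutions of Euler's equation}, Comm. Math. Phys. 165 (1994).

\bibitem{DS09} C. De Lellis and L. Sz\'ekelyhidi Jr., \emph{The Euler equations as a differential inclusion}, Ann. of Math. 170 (2009).

\bibitem{DS13} C. De Lellis and L. Sz\'ekelyhidi Jr., \emph{Dissipative continuous Euler flows}, Invent. Math. 193 (2013).

\bibitem{ED} G. L. Eyink and T. D. Drivas, \emph{Cascades and dissipative anomalies in relativistic fluid turbulence}, Phys. Rev. X 8 (2018), 011023.

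\bibitem{FB} Y. Four\`es-Bruhat, \emph{Th\'eor\`emes d'existence en m\'ecanique des fluides relativistes}, Bull. Soc. Math. France 86 (1958).

\bibitem{GS} M. Giardi and L. Sz\'ekelyhidi Jr., \emph{Onsager's conjecture for ideal magnetohydrodynamics}, arXiv:2609.19506.

\bibitem{GK} V. Giri and H. Kwon, \emph{On non-uniqueness of continuous entropy solutions to the isentropic compressible Euler equations}, Arch. Ration. Mech. Anal. 245 (2022).

\bibitem{GR} V. Giri and R.-O. Radu, \emph{The Onsager conjecture in 2D: a Newton--Nash iteration}, Invent. Math. 238 (2024).

\bibitem{GMS} P. Gwiazda, M. Mich\'alek and A. \'Swierczewska-Gwiazda, \emph{A note on weak solutions of conservation laws and energy/entropy conservation}, Arch. Ration. Mech. Anal. 229 (2018).

\bibitem{IsB} P. Isett, \emph{H\"older continuous Euler flows in three dimensions with compact support in time}, Annals of Mathematics Studies 196, Princeton University Press, 2017.

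\bibitem{Is} P. Isett, \emph{A proof of Onsager's conjecture}, Ann. of Math. 188 (2018).

\bibitem{Ka} A. K\"all\'en, \emph{Isometric embedding of a smooth compact manifold with a metric of low regularity}, Ark. Mat. 16 (1978).

\bibitem{LR} P. G. LeFloch and A. D. Rendall, \emph{A global foliation of Einstein--Euler spacetimes with Gowdy-symmetry on $T^3$}, Arch. Ration. Mech. Anal. 201 (2011).

\bibitem{MQ} S. Mao and P. Qu, \emph{An Onsager-type theorem for the compressible Euler equations}, arXiv:2610.41499.

\bibitem{Na} J. Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math. 60 (1954).

\bibitem{On} L. Onsager, \emph{Statistical hydrodynamics}, Nuovo Cimento Suppl. 6 (1949).

\bibitem{Sy} J. L. Synge, \emph{Relativity: The General Theory}, North-Holland, 1960.

\end{thebibliography}

\end{document}
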